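\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\BB{\mathfrak B}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cZ{\mathcal Z}
\renewcommand\phi{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\|#1\|}
\newcommand\pscal[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Loc}{Loc}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{\bf Existence of a stable Fermi sea in three-dimensional band insulators with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
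In a band insulator, the electrons fill all the bands below a spectral gap. This Fermi sea is known to survive weak short-range interactions. The Coulomb force is not of this kind: in three dimensions, even the interaction between two neutral fluctuations of the sea fails to be summable.

We prove that the sea is stable under a weak unscreened Coulomb repulsion. On dyadic tori, the many-body Hamiltonian has a unique ground state and a gap which is bounded below uniformly in the volume, by a number arbitrarily close to the free gap. The band structure is arbitrary, provided that its Chern numbers vanish. No symmetry and no smallness of the hopping is assumed. The proof is a fixed-point argument in which the linear polarization of the sea is taken out of the iteration, as in the construction of Dirac's polarized vacuum by Hainzl, Lewin and S\'er\'e.
\end{abstract}

\section{Introduction}
In the tight-binding description of a crystal, an electron is a vector of $\ell^2(\Z^3,\C^n)$, and its energy is a self-adjoint operator
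$$(h\psi)(x)=\sum_{y\in\Z^3}h(x-y)\psi(y)$$
with an exponentially decaying kernel. We put the Fermi level at $0$. The crystal is an insulator when the spectrum of $h$ avoids an interval $(-m;m)$, $m>0$. Independent electrons then occupy the range of
$$P^0:=\chi_{(-\infty;0)}(h),$$
and every other state costs an energy at least $m$. This \emph{Fermi sea} is the solid-state counterpart of the Dirac sea.

Let us now switch on the repulsion between the electrons. We work on the torus $\Lambda=(\Z/L\Z)^3$, with $h$ periodized. The Coulomb potential is $v=(-\Delta)^{-1}$, where $\Delta$ is the lattice Laplacian and where $v$ is set to zero on constants, which accounts for a neutralizing background. For $1\ll|x|\ll L$ one has $v(x)\simeq(4\pi|x|)^{-1}$. The Hamiltonian acts on the fermionic Fock space over $\ell^2(\Lambda,\C^n)$ by
\begin{equation}\label{H}
H_L=d\Gamma(h)+\frac\alpha2\sum_{x,y\in\Lambda}v(x-y)N_xN_y ,
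\end{equation}
where $N_x$ is the number of electrons at $x$ and $\alpha\geq0$. Let $\lambda_0\leq\lambda_1$ be its two lowest eigenvalues, counted with multiplicity. The crystal remains an insulator if
\begin{equation}\label{gap}
\fbox{$\displaystyle \lambda_1(H_L)-\lambda_0(H_L)\geq\gamma>0$}
\end{equation}
with $\alpha>0$ and $\gamma$ \emph{independent of $L$}. This property is the starting point of the many-body theory of dielectrics \cite{Kohn}.

For short-range interactions, \eqref{gap} was proved by Hastings \cite{Ha}, De Roeck and Salmhofer \cite{DS}, and Koma \cite{Ko}; see also \cite{Ya,MZ,NSY}. Lapa and Levin \cite{LL} treated summable power laws for a class of essentially classical models. They asked how stability can be established beyond summability, and in particular for the Coulomb interaction. For \eqref{H} one has $\sum_x|v(x)|\sim L^2$, so that criteria based on summability need $\alpha\lesssim L^{-2}$. The Fermi sea with Coulomb forces is well understood in the reduced Hartree--Fock approximation \cite{CDL,CL}, but this says nothing about the spectrum of $H_L$. We know of no published proof of \eqref{gap} for a polarizable three-dimensional insulator.

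In this paper we prove \eqref{gap}, for small $\alpha$ and dyadic $L$, whenever the Chern numbers of $P^0$ vanish. This covers every time-reversal invariant insulator, including polar crystals and strong topological insulators.

\bigskip

Our argument has a parallel in the work of Hainzl, Lewin and S\'er\'e \cite{HLS} on the polarized Dirac vacuum in a mean-field model. These authors measure everything relative to the free sea. They observe that the naive iteration for the vacuum contains a term of size $\alpha$ times the logarithm of the cut-off. This term is the linear polarization, and it is explicit. They move it to the other side of the equation and apply Banach's theorem to the remainder.

A logarithm is also the first obstacle here, but it is an infrared one. The fluctuations of the sea are dipoles, which interact like $|x|^{-3}$, and an estimate by absolute values produces $\alpha\log L$. Again the dangerous part is the linear polarization. It corresponds to a Gaussian model, which is exactly solvable. We compare the true model, scale by scale, with a Gaussian model having an unknown dielectric function. A fixed point then determines this function together with the difference between the two models.

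A second obstacle is that an electron and its hole can stay at distance $d$ during a time $t$ for a cost of order $t+d$, while they feel the electric field on a surface of area $td$. We deal with this by keeping long dipoles as exact phase factors until the scale of their length is reached. This uses the sign of $\alpha$. A third obstacle is that the interaction is instantaneous, so that time is not rescaled along with space. We do not follow any decay in time through the scales. We only prove that a partition function with complex weights does not vanish, and we recover the gap by analyticity.

The multiscale framework is that of the classical dipole gas, due to Gaw\c edzki and Kupiainen \cite{GK} and to Brydges and Yau \cite{BY}; see also \cite{Br}. Dimock and Hurd \cite{DH} applied it to the infrared problem of Euclidean QED. From these works we take the polymer norms, the treatment of large fields by summation by parts, and the extraction of low-order terms. Linear terms are tuned as in \cite{ABKM}. The passage from absence of zeros to a gap goes back to Penrose and Lebowitz \cite{PL}. None of these results applies to \eqref{H} as it stands, and all the estimates we need are proved below.

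\bigskip

Section \ref{sec:results} contains the statements. Section \ref{sec:proof1} reduces the gap to a theorem on polymer gases, which is proved in Section \ref{sec:proof2}. The Appendix recalls the Gaussian representation of $e^{-\beta H_L}$.

\section{Model and main results}\label{sec:results}

\subsection{Stability of the Fermi sea}
\begin{definition}
The operator $h$ is a \emph{band insulator with gap $m$} if its spectrum does not meet $(-m;m)$, and if there is a translation-invariant unitary $W$ with exponentially decaying kernel such that $W^*P^0W=p_-$ is a constant orthogonal projector of $\C^n$.
\end{definition}

The columns of $W$ are Wannier functions. By a theorem of Panati \cite{Pa,BPCMM}, an analytic family of projectors over the three-dimensional torus has an analytic periodic orthonormal frame if and only if its three first Chern numbers vanish. Applied to $P^0$ and $1-P^0$, this shows that $W$ exists exactly when the Chern numbers of $P^0$ are zero. Time-reversal symmetry implies this condition.

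\begin{thm}[Stability of the Fermi sea]\label{main}
Let $h$ be a band insulator with gap $m$, and let $0<\gamma<m$. There exists $\alpha_0>0$ such that, for all $0\leq\alpha\leq\alpha_0$ and all $L=2^p$,
$$\lambda_1(H_L)-\lambda_0(H_L)\geq\gamma .$$
In particular $H_L$ has a unique ground state in the whole Fock space. This state is neutral: it contains $L^3\,\mathrm{rank}(p_-)$ electrons.
\end{thm}

As a consequence, the sea screens a weak external charge only partially.

\begin{cor}[The sea is a dielectric]\label{dielectric}
In the situation of Theorem \ref{main}, let $\nu$ be a real function on $\Lambda$, and let $e(t)$ be the ground state energy of \eqref{H} with $N_x$ replaced by $N_x-t\nu(x)$. Then
$$\big(1-C_h\alpha\gamma^{-2}\big)\,\alpha\pscal{\nu,v\nu}\leq e''(0)\leq\alpha\pscal{\nu,v\nu},$$
where $C_h$ only depends on $h$.
\end{cor}

\begin{remark}\rm
We take $L$ dyadic because the proof tiles the torus by equal cubes at all scales. Other values of $L$, non-zero Chern numbers, and the convergence of the ground state as $L\to\infty$ are not treated. Our $\alpha_0$ is far below physical values.
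\end{remark}

\subsection{Polymers in a Gaussian field}\label{sec:polymers}
Theorem \ref{main} is deduced from a statement which involves no fermions.

\medskip

\noindent{\it The field.} Let $\BB$ be the space of continuous real functions on $[0;1]$ such that $u(0)=0$ and
$$|u|:=\Big(\iint\frac{|u(\tau)-u(\tau')|^4}{|\tau-\tau'|^{5/2}}\,d\tau\,d\tau'\Big)^{1/4}<\infty .$$
It is a separable Banach space which carries the Wiener measure, and $\sup_\tau|u(\tau)|\leq C|u|$ by Sobolev's inequality. Since $|\cdot|$ is an $L^4$ norm, the derivative $J(u)$ of $|u|^2$ is $6$-Lipschitz. Hence
\begin{equation}\label{smooth}
|u+u'|^2\leq|u|^2+J(u)u'+3|u'|^2 .
\end{equation}
Let $M\geq3$. The elements $k$ of $\Z/M\Z$ are called \emph{slices}. We consider the centered Gaussian field $\phi(x,k)\in\BB$ with covariance
\begin{equation}\label{cov}
\EE\,\phi(x,k;\tau)\phi(y,k';\tau')=\sigma^2\delta_{kk'}\,v(x-y)\min(\tau,\tau').
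\end{equation}
The letter $E$ denotes any $\BB^3$-valued function of $(x,k)$, with $|E|^2=\sum_i|E_i|^2$. The main example is the forward lattice gradient $E=\nabla\phi$.

\medskip

\noindent{\it Cells.} Let $R_0,\ell_0\geq64$ be powers of $2$. A dyadic $L\geq R_0\ell_0$ can be written $L=R_N$, where $R_{j+1}=\ell_jR_j$ and each $\ell_j\in[\ell_0;\ell_0^2]$ is a power of $2$. The torus is tiled by nested cubes of side $R_j$, called $j$-blocks. A \emph{$j$-cell} is a pair $c=(B,k)$ made of a $j$-block and a slice, and $\cC_j$ is the set of all $j$-cells. Distances in $\Lambda$ are taken in the sup norm. We denote by $B^*$ the union of $B$ and of the blocks which touch it. For $S\subset\cC_j$, we let $S^+$ consist of the cells $(B',k)$ such that $B'\subset B^*$ for some $(B,k)\in S$. We put
$$\norm{E}_c=\max_{0\leq p\leq2}\ \max_{x\in B^*}R_j^{3/2+p}|\nabla^pE(x,k)|,$$
and we write $[E]_c$ for the same maximum over $p=1,2$ only. Finally
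$$g(S,E)=\sum_{c=(B,k)\in S}\Big(\sum_{x\in B}|E(x,k)|^2+[E]_c^2\Big).$$
Note that $\norm E_c^2\leq Cg(\{c\},E)$. For a function $F$ of the field, we set
\begin{equation}\label{normS}
\norm F_S=\sup\Big\{|F(E+\eta)|\,e^{-g(S,E)}\ :\ E\text{ real},\ \eta\text{ complex},\ \max_{c\in S}\norm\eta_c<1\Big\},
\end{equation}
where $F$ is required to be holomorphic on this set of fields. If $\norm F_S<\infty$, Liouville's theorem shows that $F$ only depends on the values of $E$ within distance $2R_j$ of $S$, in the same slices.

\medskip

\noindent{\it Polymers.} A \emph{dipole} is a triple $(x,y,k)$ with $x,y\in\Lambda\cup\{\infty\}$, not both infinite. Its length is the distance from $x$ to $y$, which is infinite if an end is at $\infty$. Given $\kappa\geq0$ and a finite multiset $D$ of dipoles, we put
$$\theta_D(\phi)=\kappa\sum_{(x,y,k)\in D}\big(\phi(x,k;1)-\phi(y,k;1)\big),\qquad\phi(\infty,k):=0 .$$
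A \emph{$j$-polymer} is a pair $(S,D)\neq(\emptyset,\emptyset)$ with $S\subset\cC_j$. The set $S$ need not be connected. Let $Z(D)$ be the set of $j$-cells containing an end of a dipole of $D$. Two polymers are \emph{compatible} if $S\cap S'=\emptyset$ and $Z(D)\cap Z(D')=\emptyset$. We let $\diam(S,D)$ be the diameter in $\Lambda$ of the union of all the blocks and ends, regardless of their slices. If some end is at $\infty$, we set $\diam(S,D)=L$.

An \emph{activity} is a family of functions $K(S,D;E)$ which is covariant under translations of the slices and under translations by $R_j\Z^3$. Given $b\geq e^4$, we set $b_j=b\,e^{2^{-j}}$. We also set $\mu_j(D)=4^j$ if $D\neq\emptyset$, and $\mu_j(\emptyset)=1$. The Banach space $\cK_j$ consists of the activities for which
\begin{equation}\label{normK}
\norm K_j=\frac1{|\cC_j|}\sum_{(S,D)}e^{10|S|}\,b_j^{|D|}\mu_j(D)\Big(1+\frac{\diam(S,D)}{R_j}\Big)^4\norm{K(S,D)}_S
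\end{equation}
is finite. For $j=0$ we also use the stronger norm $\norm K_*$, obtained by replacing $10$ by $11$ in \eqref{normK} and $g$ by $g/2$ in \eqref{normS}. The partition function is
$$\cZ(K;E,\phi)=\sum_{p\geq0}\frac1{p!}\ \sum_{\substack{(S_1,D_1),\dots,(S_p,D_p)\\ \text{pairwise compatible}}}\ \prod_{i=1}^pK(S_i,D_i;E)\,e^{i\theta_{D_i}(\phi)} .$$

\begin{thm}[Absence of zeros]\label{zeros}
There is an absolute constant $\ell_0$ such that, for every $R_0$, one can find $b,\sigma,\kappa_0,\eta_0>0$, independent of $L$ and $M$, with the following property. If $\kappa\leq\kappa_0$, if $\norm K_*\leq\eta_0$ and if $\cZ(K;\nabla\phi,\phi)$ is integrable, then
$$\EE\,\cZ(K;\nabla\phi,\phi)\neq0 .$$
\end{thm}

The activity is complex here, and it is not assumed to be even in $E$.

\subsection{Idea of the proof of Theorem \ref{zeros}: the fixed-point scheme}
We integrate the field one scale at a time, which gives maps $\Phi_j$ from $\cK_j$ to $\cK_{j+1}$. A large block contains $\ell^3$ small ones, and each power of $E$ brings a factor $\ell^{-3/2}$. Hence cubic and higher terms contract. Linear terms grow, but their sum over the torus vanishes, so they can be adjusted freely at the first scale.

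Quadratic terms neither grow nor contract. A direct iteration would allow them to drift at each of the $N\sim\log L$ steps. However, for a purely quadratic interaction with kernel $\eps$, we can compute the response to a uniform field, and it is the same at all scales. The corresponding trajectory $G_j(\eps)$ therefore stays small. We look for the true trajectory in the form
$$K_j=G_j(\eps)+d_j,\qquad\norm{d_j}_j=O(2^{-j}),$$
and solve for $\eps$ and $(d_j)$ together.

\section{Proof of Theorem \ref{main}}\label{sec:proof1}
In this section we take Theorem \ref{zeros} for granted.

\subsection{Preliminaries}
Consider a measure space of objects with a symmetric relation $\sim$. We write integrals as sums. Let $\mathcal T(\xi_1,\dots,\xi_p)$ be the number of trees on $\{1,\dots,p\}$ such that $\xi_i\sim\xi_{i'}$ for every edge $ii'$. The following bound is standard \cite{KP}.

\begin{lemma}\label{tree}
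Let $w,a\geq0$ and $0<t\leq1$ satisfy $\sum_{\xi'\sim\xi}w(\xi')e^{a(\xi')}\leq t\,a(\xi)$ for all $\xi$. Then
$$\sum_{p\geq2}\frac1{(p-1)!}\sum_{\xi_2,\dots,\xi_p}\mathcal T(\xi_1,\dots,\xi_p)\prod_{i\geq2}w(\xi_i)\leq t\,e^{a(\xi_1)} .$$
\end{lemma}

\noindent{\it Proof.} Replacing $w$ by $w/t$, we may assume $t=1$. Let $\Sigma_d(\xi_1)$ be the sum restricted to trees of depth at most $d$, with the term $1$ added for $p=1$. Then $\Sigma_{d+1}(\xi)=\exp\sum_{\xi'\sim\xi}w(\xi')\Sigma_d(\xi')$. By induction $\Sigma_d\leq e^a$. \qed

\medskip

We shall combine it with Penrose's inequality \cite{Pe}: if $f_{ii'}=-1$ when $\xi_i\sim\xi_{i'}$ and $f_{ii'}=0$ otherwise, then
\begin{equation}\label{penrose}
\Big|\sum_{\mathcal G\text{ connected graph on }\{1,\dots,p\}}\ \prod_{ii'\in\mathcal G}f_{ii'}\Big|\leq\mathcal T(\xi_1,\dots,\xi_p).
\end{equation}

\subsection{The determinant relative to the free sea}
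Let $T>0$ and $\kappa=\sqrt{\alpha T}/\sigma$. We regard $\phi_k(\tau)=\phi(\cdot,k;\tau)$ as a multiplication operator, and we set
$$\Omega_k=e^{i\kappa\phi_k(1)},\qquad Y_k'(\tau)=-Te^{-i\kappa\phi_k(\tau)}h\,e^{i\kappa\phi_k(\tau)}Y_k(\tau),\qquad Y_k(0)=1 .$$
With $U_k=\Omega_kY_k(1)$, it is shown in the Appendix that
\begin{equation}\label{HS}
\tr e^{-MTH_L}=\EE\det(1+U_M\cdots U_1).
\end{equation}
Let $p_+=1-p_-$. We have $W^*hW=h_+\oplus(-h_-)$ with $h_\pm\geq m$. We define $V_k$ and $X$ by
$$W^*U_kW=\Omega_k\big(e^{-Th_+}\oplus e^{Th_-}+V_k\big),\qquad X=1\oplus(-e^{-Th_-}).$$
Thus $V_k=0$ when $\phi=0$. Let $Q$ be the operator on $\bigoplus_k\ell^2(\Lambda,\C^n)$ with blocks
\begin{equation}\label{Q}
\begin{gathered}
Q_{k,k}=-XV_kp_-,\qquad Q_{k,k+1}=-e^{-Th_-}p_-\Omega_k^{-1},\\
Q_{k+1,k}=-(e^{-Th_+}+XV_{k+1})\,p_+\Omega_k ,
\end{gathered}
\end{equation}
where the signs of the two blocks joining the slices $M$ and $1$ are reversed.

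\begin{lemma}\label{det}
Almost surely, $\det(1+U_M\cdots U_1)=e^{MT\tr h_-}\det(1+Q)$.
\end{lemma}

\noindent{\it Proof.} Up to a sign, the left side is the determinant of the map $(\psi_k)\mapsto(\psi_{k+1}-W^*U_kW\psi_k)$, with $\psi_{M+1}=-\psi_1$. We multiply the $k$-th row by $X\Omega_k^{-1}$, and we take $\Omega_k^{-1}p_+\psi_{k+1}+p_-\psi_k$ as the $k$-th variable. The map becomes $1+Q$. Since $\sum_x\phi(x,k)=0$, the factors $\Omega_k$ do not change the determinant. This gives the identity up to a sign which does not depend on $\phi$. At $\phi=0$ both sides are positive. \qed

\medskip

Let $Q^s$ be obtained from $Q$ by multiplying the blocks $Q_{k,k+1}$ and $Q_{k+1,k}$ by $s\in\C$. We define
$$Z_M(s)=\EE\det(1+Q^s).$$

\subsection{Expansion in loops}
\begin{lemma}\label{loops}
There are $T,\alpha_0,L_0>0$ such that $Z_M(s)\neq0$ whenever $|s|\leq e^{\gamma T}$, $0\leq\alpha\leq\alpha_0$, $L\geq L_0$ is dyadic and $2^M\geq(1+L)^4$.
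\end{lemma}

\noindent{\it Proof.} Fix $\gamma'\in(\gamma;m)$. The symbols of $h_\pm$ are analytic, and their Hermitian parts are at least $\gamma'$ in a thin complex strip. By a shift of contour there is $\mathsf c>0$ such that the kernels of $h$ and $W$ are summable against $e^{3\mathsf c|x|_1}$, and
\begin{equation}\label{heat}
\sum_{x\in\Z^3}\norm{e^{-Th_\pm}(x)}\,e^{3\mathsf c|x|_1}\leq Ce^{-\gamma'T}.
\end{equation}
We take $R_0\geq104/\mathsf c$. Theorem \ref{zeros} then fixes $b,\sigma,\kappa_0,\eta_0$, and we put $L_0=R_0\ell_0$. In this proof, $C$ may depend on these constants and on $h$, but not on $T,L,M$. Let $\eta_1>0$ be small.

\medskip

{\bf Step 1: Matrix elements.} We insert the Dyson series of $Y_k(1)$ in $X\Omega_k^{-1}W^*\Omega_kY_k(1)W$ and write out all the kernels. A matrix element becomes an integral over \emph{words} $\omega$, that is, over sequences of points of $\Z^3$, orbitals and times. The field only enters through phases of the form $e^{i\kappa(\phi_k(x',\tau)-\phi_k(x,\tau))}$, where $x,x'$ are consecutive points.

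We join consecutive points by shortest lattice paths, chosen covariantly. Let $r(\omega)$ be the total length, and let $S_\omega$ be the set of $0$-cells met by the path, in the slice of the row. Then $|S_\omega|\leq8(1+r/R_0)$. The total phase is $e^{i\theta_\omega(\nabla\phi)}$, where $\theta_\omega$ is a real linear form such that
$$|\theta_\omega(E)|\leq C\kappa\,r(\omega)\max_{c\in S_\omega}\norm E_c .$$
Therefore, apart from the factors $\Omega_k^{\pm1}$ displayed in \eqref{Q}, each matrix element of $Q^s$ has the form $\int f_\omega(\nabla\phi)\,d\varrho(\omega)$. There are two kinds of words, and the following bounds are for all the words of one row.
\begin{itemize}
\item The words coming from $e^{-Th_\pm}$ have $f_\omega=1$, and $\int e^{3\mathsf cr}d|\varrho|\leq Ce^{-(\gamma'-\gamma)T}$ by \eqref{heat}. We fix $T$ so that this is at most $\eta_1$.
\item The words coming from $XV_k$ have $f_\omega=e^{i\theta_\omega}-1$, and $\int e^{3\mathsf cr}d|\varrho|\leq C_T$, with $C_T\geq1$.
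\end{itemize}
We set $w(\omega)=1$ for the first kind. For the second kind we set $w=2e^{\mathsf cr}$ if $r>r_0$, and $w=\eta_2:=\eta_1/C_T$ if $r\leq r_0$. For $r_0$ large, each row satisfies
\begin{equation}\label{row}
\int w(\omega)\,e^{13|S_\omega|}(1+r(\omega))^4\,d|\varrho|(\omega)\leq C\eta_1 .
\end{equation}

We claim that, for $\kappa$ small and for any words belonging to distinct rows,
\begin{equation}\label{prodwords}
\prod_\omega|f_\omega(E+\eta)|\leq e^{g(S,E)/2}\prod_\omega w(\omega),\qquad S=\bigcup S_\omega,
\end{equation}
where $E$ and $\eta$ are as in \eqref{normS}. Words of the first kind, and words with $r>r_0$, satisfy $|f_\omega|\leq w$. The others satisfy $|f_\omega|\leq3$, and at most $n_0=n(R_0+2r_0)^3$ of them meet a given cell. Choose $t$ so that $\norm E_c>t$ implies $e^{g(\{c\},E)/2}\geq(3/\eta_2)^{n_0}$. Then choose $\kappa$ so small that these words satisfy $|f_\omega|\leq\eta_2$ as soon as $\norm E_c\leq t$ on $S_\omega$. This proves \eqref{prodwords}. Together with $\kappa\leq\kappa_0$, it fixes $\alpha_0$.

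\medskip

{\bf Step 2: Loops.} By Leibniz's formula, $\det(1+Q^s)$ is a sum over families of disjoint oriented cycles in the index set. A cycle of length $p$ has weight $(-1)^{p-1}$ times the product of its matrix elements. We call \emph{loop} a cycle with one word chosen for each element. Its support is the union of the sets $S_\omega$. The reversed signs in \eqref{Q} only contribute through the winding number around $\Z/M\Z$, so the weights are covariant.

A loop collects a factor $\Omega_k(y)$ each time it crosses between the slices $k$ and $k+1$ in one direction, and a factor $\Omega_k(y)^{-1}$ in the other direction. In both cases $(y,k)$ lies in a cell of its support. We pair opposite factors into dipoles as far as possible, averaging over all maximal pairings, and we pair the remaining factors with $\infty$. The product of these factors is then $e^{i\theta_D(\phi)}$, with $|D|\leq p$. An end at $\infty$ only occurs for a winding loop. In that case $p\geq M$, so that $(1+L)^4\leq2^p$.

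In each family of disjoint loops we now merge those whose supports overlap. This gives $\det(1+Q^s)=\cZ(K;\nabla\phi,\phi)$, where $K(S,D)$ is the sum over the connected families of disjoint loops with total support $S$ and dipoles $D$. The weight of such a family in $\norm K_*$ is at most $\prod_\omega Ce^{11|S_\omega|}(1+r(\omega))^4w(\omega)$, by \eqref{prodwords}. By \eqref{row}, the sum of these weights over single loops, with an additional factor $e^{2|S|}$, is at most $|\cC_0|\sum_{p\geq1}(C\eta_1)^p$. By covariance, Lemma \ref{tree} applies with $a=|S|$, and it yields $\norm K_*\leq C\eta_1$. The determinant is bounded, so Theorem \ref{zeros} applies when $C\eta_1\leq\eta_0$. \qed

\subsection{End of the proof of Theorem \ref{main}}
Fix a dyadic $L\geq L_0$ and let $M\to\infty$. Constants may now depend on $L$ and $T$, but not on $M$. The slices are independent, so $Z_M(0)=z^M$ with $z\neq0$. By Lemma \ref{loops},
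$$f_M(s)=\frac1M\log\frac{Z_M(s)}{Z_M(0)}$$
is holomorphic for $|s|\leq e^{\gamma T}$. Moreover $\mathrm{Re}\,f_M\leq C$ there, since $\norm{Q^s}\leq C$. By the Borel--Carath\'eodory inequality, its $p$-th Taylor coefficient is bounded by $2Ce^{-\gamma Tp}$.

For $p<M$ this coefficient does not depend on $M$. To see this, give each link $(k,k+1)$ its own variable $s_k$ and expand the logarithm. The coefficient of a monomial can be computed by setting all the other variables to zero. If the degree is less than $M$, this cuts the circle into open chains. The expectation factorizes over these chains, and the reversed sign disappears by a conjugation. Hence the coefficient vanishes unless the links involved form an arc, and then it is the same as for a single open chain. There are $M$ arcs of each length.

It follows that $|f_M(1)-f_{2M}(1)|\leq Ce^{-\gamma TM}$. With $\beta=MT$, formula \eqref{HS} and Lemma \ref{det} give
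$$\log\frac{(\tr e^{-\beta H_L})^2}{\tr e^{-2\beta H_L}}\leq C\beta e^{-\gamma\beta}.$$
The quotient is at least $1+2^{-nL^3}e^{-\beta(\lambda_1-\lambda_0)}$. Letting $\beta\to\infty$, we find $\lambda_1-\lambda_0\geq\gamma$.

The finitely many $L<L_0$ are covered by ordinary perturbation theory, after decreasing $\alpha_0$. The ground state is simple for all $\alpha\in[0;\alpha_0]$, so its particle number is the same as for $\alpha=0$. \qed

\medskip

\noindent{\it Proof of Corollary \ref{dielectric}.} Let $\Psi$ be the ground state, $f=\alpha v\nu$ and $A=\sum_xf(x)N_x$. Then $e''(0)=\alpha\pscal{\nu,v\nu}-2\pscal{A\Psi,(H_L-\lambda_0)^{-1}A\Psi}$, where the resolvent is restricted to $\Psi^\perp$. The subtracted term is non-negative. By the gap, it is at most
$$\gamma^{-2}\pscal{\Psi,[A,[d\Gamma(h),A]]\Psi}\leq C_h\gamma^{-2}\pscal{f,-\Delta f}=C_h\gamma^{-2}\alpha^2\pscal{\nu,v\nu}.\qquad\qed$$

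\section{Proof of Theorem \ref{zeros}}\label{sec:proof2}
From now on $C$ denotes an absolute constant, and $\ell_0$ is large. When $j$ is fixed, we write $R=R_j$, $R'=R_{j+1}$ and $\ell=\ell_j$. We call the $j$-cells \emph{fine} and the $(j+1)$-cells \emph{coarse}. The coarse cell containing $c$ is $\pi(c)$. If $c$ lies within distance $R'/2$ of a coarse cell $\bar c$ of the same slice, then
\begin{equation}\label{scaling}
\norm E_c\leq\ell^{-3/2}\norm E_{\bar c},\qquad[E]_c\leq\ell^{-5/2}[E]_{\bar c}.
\end{equation}

\subsection{Preliminaries}

\subsubsection{An estimate for large fields}
For a $\BB$-valued field $\zeta$ and a fine cell $c=(B,k)$, let
$$\pscal\zeta_c=\max_{0\leq p\leq3}\ \max_{x\in B^*}R^{1/2+p}|\nabla^p\zeta(x,k)|.$$

\begin{lemma}\label{large}
There is an absolute constant $C_2$ such that, for every set $Y$ of fine cells and all real $E,\zeta$,
$$g(Y,E+\nabla\zeta)\leq\hat g(Y,E)+C_2\sum_{c\in Y}\pscal\zeta_c^2,\qquad
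\hat g(Y,E):=\sum_{c\in Y^+}\Big(\sum_{x\in c}|E|^2+C_2[E]_c^2\Big).$$
The cells lying in a coarse cell $\bar c$ contribute at most $g(\{\bar c\},E)$ to $\hat g(Y,E)$. They contribute at most $g(\{\bar c\},E)/2$ if $\bar c$ contains at most $\ell$ cells of $Y$.
\end{lemma}

It is essential that $\sum|E|^2$ has the coefficient $1$ in $\hat g$, since the lemma is used at every scale.

\medskip

\noindent{\it Proof.} By \eqref{smooth}, the only term which needs care is $\sum_{x\in Y}J(E_i(x))\nabla_i\zeta(x)$. We sum by parts along the lines of direction $i$. As $J$ is Lipschitz, the interior terms are at most $C\sum_{c\in Y}[E]_c\pscal\zeta_c$. A face between $c\in Y$ and $c'\notin Y$ gives at most $C\norm E_{c'}\pscal\zeta_c$. Here $c'\in Y^+\setminus Y$, and each $c'$ occurs at most six times. Since $\norm E_{c'}^2\leq Cg(\{c'\},E)$, Young's inequality proves the first claim.

By \eqref{scaling}, the cells in $\bar c$ contribute at most $\sum_{x\in\bar c}|E|^2+C_2\ell^{-2}[E]^2_{\bar c}$. In the last case of the lemma, $\bar c$ contains at most $27\ell+6\ell^2$ cells of $Y^+$, and each of them contributes at most $C\ell^{-3}\norm E_{\bar c}^2$. \qed

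\subsubsection{Decomposition of the field}
The next lemma is a variant of the finite-range decompositions of \cite{BGM,Ba}.

\begin{lemma}\label{frd}
In law, $\phi=\zeta_0+\dots+\zeta_{N-1}$, where the $\zeta_j$ are independent, centered, translation-invariant Gaussian fields with independent slices. The restrictions of $\zeta_j$ to sets at mutual distance larger than $R_{j+1}$ are independent. If $\sigma$ is small enough in terms of $R_0$ and $\ell_0$, then for all $S\subset\cC_j$,
\begin{equation}\label{fernique}
\EE\exp\Big((C_2+1)\sum_{c\in S}\pscal{\zeta_j}_c^2\Big)\leq2^{|S|}.
\end{equation}
\end{lemma}

\noindent{\it Proof.} Write the symbol of $-\Delta$ as $12\sin^2t$. With $n_i=\lfloor R_i/40\rfloor$, let
$$f_i=\Big(\frac{\sin n_it}{n_i\sin t}\Big)^{20},\qquad F_j=\prod_{i=1}^jf_i(2-f_i)\quad(0\leq j<N),\qquad F_N=0.$$
Each $F_j$ is a polynomial in $\sin^2t$ of degree at most $R_j$, with values in $[0;1]$. We define $\zeta_j$ by \eqref{cov}, replacing $v$ by the operator with symbol $(F_j-F_{j+1})/(12\sin^2t)$, set to zero at the origin. These symbols are non-negative and they add up to that of $v$. For $j<N-1$, the numerator $F_j(1-f_{j+1})^2$ is divisible by $\sin^4t$. So the covariance is a polynomial in $\Delta$, of range at most $R_{j+1}$. For $j=N-1$ the condition on the range is empty.

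At momentum $q$ we have $F_j\leq C'(1+R_j|q|)^{-20}$, where $C'$ only depends on $R_0$. Summing over $q\neq0$, we see that for $p\leq6$, each $R_j^{1/2+p}\nabla^p\zeta_j(x,k)$ is a standard Brownian motion multiplied by a number at most $C''(R_0)\sigma$. On a cube of side at most $3R$, the maximum of $|f|$ is at most $C$ times the sum of the averages of $R^{|p|}|\nabla^pf|$ over $p\in\{0,1\}^3$. By Jensen's inequality and Fernique's theorem, $\EE\exp(8\ell^3(C_2+1)\pscal{\zeta_j}_c^2)\leq2$ for small $\sigma$. The cells split into at most $8\ell^3$ classes, in each of which the variables $\pscal{\zeta_j}_c$ are independent. H\"older's inequality gives \eqref{fernique}. \qed

\subsubsection{Linear and quadratic activities}
Let $\mathcal U$ be the Banach space of triples $u=(u^1,u^2,\eps)$. Here $u^1$ and $u^2$ are bounded complex linear forms on $\BB^3$ and $\BB^9$. The kernel $\eps=(\eps_k)_{k\in\Z/M\Z}$ is a family of bounded complex bilinear forms on $\BB^3$ such that $\eps_{-k}(e,e')=\eps_k(e',e)$. The norm is $\norm{u^1}+\norm{u^2}+\sum_k\norm{\eps_k}$.

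We define $\iota_ju\in\cK_j$ as the activity without dipoles which is made of the terms
\begin{equation}\label{lin}
R_j^{-3/2}\sum_{x\in B}u^1\big(E(x,k)\big)+R_j^{-1/2}\sum_{x\in B}u^2\big(\nabla E(x,k)\big)\qquad\text{on }S=\{(B,k)\},
\end{equation}
\begin{equation}\label{quad}
\sum_{x\in B}\eps_{k'-k}\big(E(x,k),E(x,k')\big)\qquad\text{on }S=\{(B,k),(B,k')\},
\end{equation}
for all $B,k,k'$. Then $\norm{\iota_j}\leq C$. The sum of all the terms \eqref{lin} vanishes when $E$ is a gradient. The sum of all the terms \eqref{quad} is denoted by $\mathcal M_\eps(E)$. Passing from fine to coarse blocks changes $u$ into
$$\mathsf A_ju=(\ell_j^{3/2}u^1,\ \ell_j^{1/2}u^2,\ \eps).$$

\begin{lemma}\label{gauss0}
For small $\eps$ there is an activity $G_0(\eps)\in\cK_0$ without dipoles, even in $E$ and vanishing at $E=0$, such that $\cZ(G_0(\eps);E)=e^{\mathcal M_\eps(E)}$. It is holomorphic in $\eps$, and $\norm{G_0(\eps)-\iota_0(0,0,\eps)}_0\leq C\norm\eps^2$.
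\end{lemma}

\noindent{\it Proof.} Write $\mathcal M_\eps=\sum_cF_c+\sum_{\{c,c'\}}F_{cc'}$ according to the supports in \eqref{quad}. We set $G_0(\{c\})=e^{F_c}-1$ and, for $|S|\geq2$,
$$G_0(S)=e^{\sum_{c\in S}F_c}\sum_{\mathcal G\text{ connected on }S}\ \prod_{cc'\in\mathcal G}(e^{F_{cc'}}-1).$$
Let $m_c=1+\norm E_c$. On the set of fields in \eqref{normS}, we have $|F_{cc'}|\leq2\norm{\eps_{k'-k}}m_cm_{c'}$. Choosing a spanning tree of $\mathcal G$ and using $m^d\leq d!\,e^m$, we get
$$\norm{G_0(S)}_S\leq C^{|S|}\sum_{\text{trees on }S}\ \prod_{c\in S}d_c!\prod_{\text{edges}}\norm{\eps_{k'-k}},$$
where the $d_c$ are the degrees. There are $(p-2)!/\prod(d_i-1)!$ trees on $p$ points with given degrees. Hence the sets with $|S|=p$ contribute at most $C^p\norm\eps^{p-1}$ to the norm. So $G_0$ is holomorphic and bounded near $0$, and its linear part is $\iota_0(0,0,\eps)$. \qed

\subsection{Existence of a fixed point}
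The estimates which we need are collected in the following statement.

\begin{prop}\label{step}
For $\ell_0$ large, one can choose $b,\sigma,\kappa_0$, and constants $\rho_0,C_1>0$ depending only on $\ell_0$, such that the following holds when $\kappa\leq\kappa_0$. For each $j<N$ there is a holomorphic map $\Phi_j:\{\norm K_j<\rho_0\}\to\cK_{j+1}$ with these properties.
\begin{enumerate}
\item There is a number $z_j(K)\neq0$ such that
$$\EE_{\zeta_j}\cZ(K;E+\nabla\zeta_j,\phi+\zeta_j)=z_j(K)\,\cZ(\Phi_j(K);E,\phi)$$
for all real $\phi$ and $E=\nabla\phi$. If $K$ has no dipoles, this holds for all real $E$.
\item $\Phi_j(K)(S,D;0)=0$ if $S\neq\emptyset$. If $K$ has no dipoles and is even in $E$, then the same is true of $\Phi_j(K)$.
\item There are linear maps $\Loc_j:\cK_j\to\mathcal U$ and $\Theta_j:\cK_j\to\cK_{j+1}$ such that
\begin{gather*}
\Phi_j(K)=\iota_{j+1}\mathsf A_j\Loc_jK+\Theta_jK+\Psi_j(K),\qquad\Loc_j\iota_j=1,\\
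\norm{\Loc_j}\leq C,\qquad\norm{\Theta_j}\leq C\ell_0^{-1/2},\qquad\norm{\Psi_j(K)}_{j+1}\leq C_1\norm K_j^2 .
\end{gather*}
\end{enumerate}
\end{prop}

We first explain how the theorem follows from it.

\medskip

\noindent{\it Proof of Theorem \ref{zeros}.} {\bf Step 1: The Gaussian trajectory.} Let $G_{j+1}(\eps)=\Phi_j(G_j(\eps))$. We show by induction that this is defined for all $j<N$, and that
\begin{equation}\label{Gbound}
\norm{G_j(\eps)}_j\leq C\norm\eps ,
\end{equation}
provided that $\ell_0$ is large and that $\norm\eps$ is small in terms of $\ell_0$.

Let $K\in\cK_j$ have no dipoles. On the fields which do not depend on $x$, the second-order Taylor term of $\sum_SK(S;E)$ at $0$ equals $\mathcal M_{\mathsf e(K)}$, for a unique kernel $\mathsf e(K)$. Each $K(S)$ involves at most $|S|^2$ pairs of slices. So Cauchy's estimate gives $\norm{\mathsf e(K)}\leq C\norm K_j$. Also $\mathsf e(\iota_j(0,0,\eps))=\eps$.

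If $E^0$ does not depend on $x$ and if $E$ has zero mean in each slice, then
$$\cZ(G_j;E^0+E)=e^{\mathcal M_\eps(E^0)}\cZ(G_j;E).$$
This is clear for $j=0$. It passes from $j$ to $j+1$ by (1), because $\nabla\zeta_j$ has zero mean. By (2), $G_j$ is even and vanishes at $0$. Taking $E=0$ and comparing second-order terms, we obtain the exact conservation law
$$\mathsf e(G_j(\eps))=\eps .$$

By (3), $G_{j+1}=\iota_{j+1}u+r$ with $\norm r\leq(C\ell_0^{-1/2}+C_1\norm{G_j})\norm{G_j}$. Taking even parts, we may assume that $u=(0,0,\eps')$. The conservation law gives $\eps'=\eps-\mathsf e(r)$. Thus $\norm{G_{j+1}}\leq C\norm\eps+C\norm r\leq C\norm\eps+\frac12\norm{G_j}$, which proves \eqref{Gbound}.

\medskip

{\bf Step 2: The linear terms.} Let $l_c$ be the function \eqref{lin} for $j=0$. We define
$$K^u(S,D)=K(S,D)\prod_{c\in S}e^{l_c},$$
and we add $e^{l_c}-1$ to this when $(S,D)=(\{c\},\emptyset)$. Then $\cZ(K^u)=e^{\sum_cl_c}\cZ(K)$, so that $\cZ(K^u)=\cZ(K)$ on gradient fields. For small $u$ we have $|e^{l_c}|\leq2e^{g(\{c\},E)/2}$ on the set of fields in \eqref{normS}. Hence $K^u$ is holomorphic in $u$, and
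$$\norm{K^u-\iota_0(u^1,u^2,0)}_0\leq\norm K_*+C\norm u^2 .$$

{\bf Step 3: The fixed point.} We consider sequences $r=(r_0,\dots,r_N)$ with $r_j\in\cK_j$, and the norm $\max_j2^j\norm{r_j}_j$. Given $r$ in the ball of radius $\rho$, we define
$$u_N=0,\qquad u_j=\mathsf A_j^{-1}u_{j+1}-\Loc_jr_j,\qquad d_j=\iota_ju_j+r_j .$$
Since $\norm{\mathsf A_j^{-1}}\leq1$, both $\norm{u_j}$ and $\norm{d_j}_j$ are at most $C2^{-j}\rho$. We write $u_0=(u^1,u^2,-\eps)$ and $G_j=G_j(\eps)$, and we set
\begin{align*}
\mathcal F_0(r)&=K^{u_0}-G_0-\iota_0u_0,\\
\mathcal F_{j+1}(r)&=\Theta_jd_j+\Psi_j(G_j+d_j)-\Psi_j(G_j).
\end{align*}
For small $\rho$ the map $\mathcal F$ is holomorphic. By \eqref{Gbound} and Cauchy's estimate for $\Psi_j$, its norm is at most
$$\eta_0+C\rho^2+C(\ell_0^{-1/2}+C_1\rho)\rho .$$
We choose first $\ell_0$, then $\rho$, then $\eta_0$, so that this is at most $\rho/10$. By Cauchy's estimate again, $\mathcal F$ is a contraction of the closed ball of radius $\rho/2$. Let $r$ be its fixed point, and let $K_j=G_j+d_j$. Then $K_0=K^{u_0}$. Moreover, by (3),
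$$\Phi_j(K_j)-G_{j+1}=\iota_{j+1}\mathsf A_j(u_j+\Loc_jr_j)+r_{j+1}=d_{j+1}.$$
So $(K_j)$ is an exact trajectory, and it remains in the domain of the maps $\Phi_j$.

\medskip

{\bf Step 4: Conclusion.} By Lemma \ref{frd}, Step 2 and (1),
$$\EE\,\cZ(K;\nabla\phi,\phi)=\cZ(K_N;0,0)\prod_{j<N}z_j(K_j).$$
By (2), only the polymers $(\emptyset,D)$ contribute to $\cZ(K_N;0,0)$. Since $b\geq e^4$ and $\norm{K_N}_N\leq1$, Lemma \ref{tree} applies to them with $a=|Z(D)|$. Together with \eqref{penrose}, it shows that $\cZ(K_N;0,0)$ is the exponential of its absolutely convergent Mayer series. Hence it is not zero. \qed

\subsection{Proof of Proposition \ref{step}: estimates}
We first study a single function $F$, attached to a set $S$ of fine cells. We then group the polymers into clusters, to which this study applies.

\subsubsection{Atoms}
Link two cells of $S$ when they lie in the same slice and their centers are at distance at most $5R$. The connected components are called \emph{atoms}. For a union $Y$ of atoms, let $1_Y$ be the indicator function of the sites within distance $2R$ of $Y$, in the same slices. Distinct atoms have disjoint such neighborhoods. Walking around a spanning tree of an atom $Y$, we see that
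\begin{equation}\label{geometry}
|\pi(Y)|\leq C(1+|Y|/\ell).
\end{equation}
We say that a holomorphic function $F$ has \emph{size $w$ on $S$} if
\begin{equation}\label{size}
|F(1_YE+\eta)|\leq w\,e^{\hat g(Y,E)}
\end{equation}
for every union $Y$ of atoms, every real $E$, and every complex $\eta$ such that $\max_{c\in S}\norm\eta_c<1$.

A \emph{piece} is a function $P$ together with a set $U_P\subset\pi(S)^+$ of coarse cells, such that $P(0)=0$ if $U_P\neq\emptyset$. Its \emph{cost} is $e^{10|U_P|}\norm P_{U_P}$, where the norm is taken at the coarse scale. We denote by $\mathsf TF$ the Taylor polynomial of $F$ of degree $2$ at the origin.

\subsubsection{The terms of order three and higher}
\begin{lemma}\label{remainder}
If $F$ has size $w$ on $S$, then $F-\mathsf TF$ is a sum of pieces, linear in $F$, with total cost at most $C\ell^{-4}e^{4|S|}w$.
\end{lemma}

\noindent{\it Proof.} Taking $Y=\emptyset$ in \eqref{size}, we see that the Taylor term of degree $p$ is bounded by $w\max_{c\in S}\norm E_c^p$. So $\tilde F=F-\mathsf TF$ has size $Cw$.

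A coarse cell is \emph{crowded} if it contains more than $\ell$ cells of $S$. An atom is \emph{good} if it has at most $\ell/20$ cells and meets no crowded cell. Let $S_0$ be the union of the other atoms. By \eqref{geometry}, and since there are at most $|S|/\ell$ crowded cells,
\begin{equation}\label{bad}
|\pi(S_0)|\leq C|S|/\ell,\qquad\text{and}\qquad|S|>\ell/20\ \text{ if }S_0\neq\emptyset .
\end{equation}
For each set $A$ of good atoms, which we identify with its union when needed, define
$$F_A(E)=\sum_{A'\subset A}(-1)^{\#(A\setminus A')}\tilde F(1_{S_0\cup A'}E),\qquad U_A=\pi(S_0\cup A)^+ .$$
Then $\tilde F=\sum_AF_A$ and $F_A(0)=0$.

Fix $A$. For each atom $Y\in A$ choose a \emph{home} $\bar c_Y\in\pi(Y)$, and let $q$ be the number of distinct homes. Then \eqref{scaling} holds for $c\in Y$ and $\bar c=\bar c_Y$. Moreover
\begin{equation}\label{UA}
|U_A|\leq125\,q+C|S|/\ell .
\end{equation}
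Let $E$ be real and let $\max_{\bar c\in U_A}\norm\eta_{\bar c}<1$. Call $Y\in A$ \emph{calm} if $\norm E_{\bar c_Y}\leq\ell^{1/10}-1$. In $F_A(E+\eta)$, we multiply the field near each calm atom $Y$ by a complex number $t_Y$, with $|t_Y|\leq\ell^{7/5}$. By \eqref{scaling}, the field on these atoms still has $\norm\cdot_c<1$, and it can be included in the variable $\eta$ of \eqref{size}. By Lemma \ref{large}, the resulting function of $(t_Y)$ is bounded by
$$C2^{\#A}w\,e^{g(U_A,E)}\prod_{\bar c}e^{-g(\{\bar c\},E)/2}.$$
The product is over the homes of the atoms which are not calm; these homes are not crowded. Each of its factors is at most $e^{-\ell^{1/5}/C}\leq\ell^{-5}$.

This function vanishes when any $t_Y$ is zero. If $S_0=\emptyset$ and all the atoms of $A$ are calm, it also vanishes to order three at the origin. We take all the $t_Y$ equal and apply the Schwarz lemma, which gives a factor $\ell^{-7/5}$ for each order of vanishing. If $S_0\neq\emptyset$, we use instead of the third-order zero that $\ell^{21/5}\leq e^{|S|}$, by \eqref{bad}. In all cases,
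$$\norm{F_A}_{U_A}\leq C2^{\#A}e^{|S|}\,\ell^{-\frac75\max(3,q)}\,w .$$
Assume that $\ell^{1/15}\geq e^{1250}$ and that $\ell$ is large compared with the constant in \eqref{UA}. Then the cost of $F_A$ is at most $C2^{\#A}e^{2|S|}\ell^{-4}w$. Finally $\sum_A2^{\#A}\leq3^{|S|}$. \qed

\medskip

The good atoms outside $A$ have disappeared from the support. This is what compensates for the absence of a rescaling of time.

\subsubsection{First and second order terms}
Let $\mathsf d=1+\diam(S)/R$.

\begin{lemma}\label{polynomial}
Let $F$ have size $w$ on $S$.

(a) $\mathsf TF$ is a sum of pieces with total cost at most $Ce^{4|S|}w$.

(b) If $\diam(S)\leq R'/4$, then $\mathsf TF$ is also the sum of $F(0)$, of terms of the form \eqref{lin} and \eqref{quad} whose coefficients have total norm at most $C\mathsf d\,e^{4|S|}w$, and of pieces with total cost at most $C\ell^{-7/2}\mathsf d^2e^{4|S|}w$.

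Both decompositions are linear in $F$. The terms \eqref{lin} and \eqref{quad} are covariant under fine translations.
\end{lemma}

\noindent{\it Proof.} Inserting $E=\sum_Y1_YE$, with the sum over the atoms, we write
$$\mathsf TF(E)=F(0)+\sum_Y\mathsf l_Y(E)+\sum_{Y,Y'}\mathsf q_{YY'}(E,E),\qquad\mathsf q_{YY'}(E,E')=\mathsf q_{Y'Y}(E',E).$$
With $\norm E_Y=\max_{c\in Y}\norm E_c$, we have $|\mathsf l_Y(E)|\leq w\norm E_Y$ and $|\mathsf q_{YY'}(E,E')|\leq2w\norm E_Y\norm{E'}_{Y'}$. We give these terms the supports $\emptyset$, $\pi(Y)$ and $\pi(Y\cup Y')$. Then (a) follows from \eqref{scaling} and \eqref{geometry}.

For (b), we carry out the next construction for each $c=(B,k)\in Y$, and we average over $c$. Let $\bar E$ and $\overline{\nabla E}$ be the averages over $c$, and let $x_B$ be the center of $B$. Near $Y$, which does not wind around the torus, put $E^{\rm aff}(x)=\bar E+(x-x_B)\cdot\overline{\nabla E}$. Then $\mathsf l_Y(E^{\rm aff})$ is the term \eqref{lin} with
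$$u^1(e)=R^{-3/2}\mathsf l_Y(e),\qquad u^2(f)=R^{-5/2}\mathsf l_Y\big((x-x_B)\cdot f\big).$$
These forms have norms at most $C\mathsf dw$. By Taylor's formula,
$$|\mathsf l_Y(E-E^{\rm aff})|\leq Cw\,\mathsf d^2\ell^{-7/2}\norm E_{\pi(c)},$$
and we give this remainder the support $\{\pi(c)\}$.

Next let $Y'$ lie in the slice $k'$, and let $c'=(B,k')$. Note that $\pi(c')\in\pi(S)^+$. We subtract from $\mathsf q_{YY'}$ the term \eqref{quad} with coefficient $R^{-3}\mathsf q_{YY'}(e,e')$, where $e,e'$ are constant fields. For $x\in B$ we have $\norm{E-E(x,k')}_{Y'}\leq C\mathsf d\,\ell^{-5/2}\norm E_{\pi(c')}$, and the same on $Y$. So the remainder is at most
$$Cw\,\mathsf d\,\ell^{-4}\norm E_{\pi(c)}\norm E_{\pi(c')},$$
and we give it the support $\{\pi(c),\pi(c')\}$. \qed

\medskip

The terms \eqref{lin} and \eqref{quad} in (b) are themselves pieces, with supports $\{\pi(c)\}$ and $\{\pi(c),\pi(c')\}$.

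\subsubsection{The dipoles}
Let $\zeta=\zeta_j$, and consider a polymer $(S,D)$. A dipole is \emph{short} if its length is at most $R'$, and \emph{long} otherwise. We join the ends of each short dipole $d$ by a shortest path, chosen covariantly. This path meets at most $C\ell$ fine cells, and $\theta_d(\phi)$ becomes a linear form $\tilde\theta_d(E)$ of $E=\nabla\phi$. If $\kappa_0\ell$ is small, then $|e^{i\tilde\theta_d(E+\eta)}|\leq2$ whenever $\norm\eta_c<1$ along the path.

For the fluctuation field, we write $\theta_D(\zeta)=\sum_{c\in Z(D)}\theta_c(\zeta)$, where $\theta_c$ collects the $n_c$ ends lying in $c$. We expand
$$e^{i\theta_D(\zeta)}=\sum_{I\subset Z(D)}\ \prod_{c\in I}\big(e^{i\theta_c(\zeta)}-1\big),\qquad|e^{i\theta_c(\zeta)}-1|\leq C\kappa n_cR^{-1/2}e^{\pscal\zeta_c^2}.$$
We call $\xi=(S,D,I)$ an \emph{item}. Let $S_\xi$ be the union of $S$, of $I$ and of the cells met by the paths. Let $D_\xi$ be the multiset of long dipoles. We also put
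$$n_\xi=|D|,\qquad\mu_\xi=\mu_j(D),\qquad\diam\xi=\diam(S_\xi,D).$$
Then
$$K(S,D;E+\nabla\zeta)\,e^{i\theta_D(\phi+\zeta)}=\sum_If_\xi(E,\zeta)\,e^{i\theta_{D_\xi}(\phi)},$$
$$f_\xi(E,\zeta)=K(S,D;E+\nabla\zeta)\prod_{d\text{ short}}e^{i\tilde\theta_d(E)}\prod_{c\in I}\big(e^{i\theta_c(\zeta)}-1\big).$$
The weight of the item is $w_\xi=\norm{K(S,D)}_S\,2^{|D|-|D_\xi|}\prod_{c\in I}C\kappa n_cR^{-1/2}$.

Let $\delta=2^{-j}/10$, so that $b_j=e^{5\delta}b_{j+1}$. Since $R\geq4^j$, we have for small $\kappa_0$
$$\sum_I\prod_{c\in I}e^{10}C\kappa n_cR^{-1/2}\leq e^{\delta|D|}.$$
We choose $b\geq2e^{10C\ell_0^2}$, so that each short dipole pays for its own path. With the notation $a(\xi)=|S_\xi|+\delta n_\xi$, we obtain
\begin{equation}\label{items}
\frac1{|\cC_j|}\sum_\xi\mu_\xi\,w_\xi\,e^{6|S_\xi|+4a(\xi)}\,b_{j+1}^{|D_\xi|}\Big(1+\frac{\diam\xi}R\Big)^4\leq C\norm K_j .
\end{equation}

\subsubsection{Definition of $\Phi_j$}
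We attach two sets of coarse cells to an item, namely $\pi(S_\xi)^+$ and $\pi(Z(D))$. We write $\xi\sim\xi'$ if the first sets meet or if the second sets meet. A \emph{cluster} $\Xi=(\xi_1,\dots,\xi_p)$ is a tuple of items which come from pairwise compatible polymers and which is connected for $\sim$. Its sets $S_\Xi$ and $D_\Xi$, and its two sets of coarse cells, are the unions of those of its items. We put $n_\Xi=\sum n_{\xi_i}$ and $\mu_\Xi=\max\mu_{\xi_i}$, and we extend $a$ and $\sim$ to clusters. Let
$$F_\Xi(E)=\frac1{p!}\,\EE_\zeta\prod_{i=1}^pf_{\xi_i}(E,\zeta).$$
By compatibility, the original sets $S$ are disjoint, and so are the sets $I$. We apply Lemma \ref{large} on a union $Y$ of atoms, and with $E=0$ on $S_\Xi\setminus Y$. Together with \eqref{fernique}, this shows that
\begin{equation}\label{clustersize}
F_\Xi\text{ has size }\frac1{p!}\prod_i2^{|S_{\xi_i}|}w_{\xi_i}\text{ on }S_\Xi .
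\end{equation}
Items in unrelated clusters are automatically compatible. They depend on $\zeta$ in different slices or at distances larger than $R'$. Therefore
\begin{equation}\label{clusters}
\EE_\zeta\cZ(K;E+\nabla\zeta,\phi+\zeta)=\sum_{p\geq0}\frac1{p!}\ \sum_{\substack{\Xi_1,\dots,\Xi_p\\ \text{pairwise unrelated}}}\ \prod_iF_{\Xi_i}(E)\,e^{i\theta_{D_{\Xi_i}}(\phi)} .
\end{equation}

We now split each $F_\Xi$ into pieces by Lemmas \ref{remainder} and \ref{polynomial}. An item is \emph{small} if $\diam\xi\leq R'/4$, in which case $D_\xi=\emptyset$. We use part (b) of Lemma \ref{polynomial} for the clusters made of one small item, and part (a) for all the others. A piece $P$ inherits $D_P$, $\mu_P$, $a(P)$ and the relation $\sim$ from its cluster.

If two pieces are unrelated, then the pairs $(U_P,D_P)$ are compatible at scale $j+1$. So the constraint in \eqref{clusters} is the product of the new compatibility condition and of $\prod_{i<i'}(1+f_{ii'})$, with $f$ as in \eqref{penrose}. We expand this last product and collect the connected components. This leads us to define
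\begin{equation}\label{Phi}
\Phi_j(K)(U,D;E)=\sum_{p\geq1}\frac1{p!}\sum_{P_1,\dots,P_p}\Big(\sum_{\mathcal G\text{ connected}}\ \prod_{ii'\in\mathcal G}f_{ii'}\Big)\prod_iP_i(E),
\end{equation}
where the pairs $(U_{P_i},D_{P_i})$ are required to be pairwise compatible, with union $(U,D)$. For $(U,D)=(\emptyset,\emptyset)$, the right side is a constant which is subject to no constraint. It therefore exponentiates, and we let $z_j(K)$ be its exponential. Once absolute convergence is established, (1) follows.

Property (2) holds because pieces with a non-empty support vanish at $0$. For the evenness, note that $\zeta$ has a symmetric law and that all our decompositions commute with $E\mapsto-E$.

\subsubsection{The nonlinear terms}
Consider items, or pieces, with any weights $\hat w\geq0$ which are invariant under coarse translations. Put
$$\mathcal X=\frac1{|\cC_{j+1}|}\sum_\xi\mu_\xi\,\hat w_\xi\,e^{2a(\xi)} .$$
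The first coarse set of $\xi$ has at most $27|S_\xi|$ elements, and the second at most $2n_\xi$. By invariance, the sum of $\hat we^a$ over the objects whose first set contains a given cell is at most $27\mathcal X$. For the second set, it is at most $2\delta^{-1}4^{-j}\mathcal X=200\,\delta\mathcal X$. Hence the assumption of Lemma \ref{tree} holds with $t=10^3\mathcal X$, if this is at most $1$. Rooting the trees at an object for which $\mu$ is largest, we find
\begin{equation}\label{grouping}
\frac1{|\cC_{j+1}|}\sum_{p\geq2}\frac1{p!}\sum_{\xi_1,\dots,\xi_p}\mathcal T(\xi_1,\dots,\xi_p)\,\max_i\mu_{\xi_i}\prod_i\hat w_{\xi_i}\leq10^3\mathcal X^2 .
\end{equation}

Related objects are at distance at most $4R'$. So, for a connected tuple, the quantity $1+\diam/R'$ is at most $\prod_iC(1+\diam\xi_i/R')$. The other weights in \eqref{normK} are submultiplicative, and $\mu_{j+1}\leq4\max\mu_{\xi_i}$.

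We first apply \eqref{grouping} to items, with
$$\hat w_\xi=Cw_\xi\,e^{5|S_\xi|+2a(\xi)}\,b_{j+1}^{|D_\xi|}(1+\diam\xi/R')^4 .$$
By \eqref{items}, $\mathcal X\leq C\ell^3\norm K_j$. Next, we give a piece $P$ of a cluster $\Xi$ the weight
$$\hat w_P=C\,\mathrm{cost}(P)\,b_{j+1}^{|D_P|}(1+\diam\Xi/R')^4 .$$
By \eqref{clustersize} and Lemmas \ref{remainder} and \ref{polynomial}, the quantity $\mathcal X$ for the pieces is $O(\norm K_j)$, and the clusters with at least two items contribute $O(\norm K_j^2)$ to it. The constants here only depend on $\ell_0$.

We then apply \eqref{penrose} and \eqref{grouping} to the pieces. The sets $U_{P_i}$ in \eqref{Phi} are disjoint, so that $\norm{\prod_iP_i}_U\leq\prod_i\norm{P_i}_{U_{P_i}}$. Thus the terms with $p\geq2$ in \eqref{Phi} are also $O(\norm K_j^2)$. All the series converge absolutely for $\norm K_j<\rho_0$, including the one which defines $z_j$. Their terms are multilinear in $K$, so $\Phi_j$ is holomorphic, and its nonlinear part $\Psi_j$ satisfies the bound in (3).

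\subsubsection{The linear term}
The linear part of $\Phi_j$ is the sum of the pieces of the single items. Consider first the terms \eqref{lin} and \eqref{quad} which Lemma \ref{polynomial}(b) produces from the small items. By covariance, their sum is $\iota_ju$ for some $u\in\mathcal U$, and we define $\Loc_jK=u$. By \eqref{items}, $\norm{\Loc_j}\leq C$. Collected according to their coarse supports, these terms give $\iota_{j+1}\mathsf A_ju$.

If $K=\iota_ju$, then all the items are small, and the integration over $\zeta$ only adds constants. The construction in Lemma \ref{polynomial}(b) then returns $u$. So $\Loc_j\iota_j=1$.

The constants $F_\xi(0)$ with $D_\xi=\emptyset$ belong to $z_j$. All the remaining pieces form $\Theta_jK$. For a small item, their total cost is at most
$$C\ell^{-7/2}\,e^{5|S_\xi|}\,w_\xi\,(1+\diam\xi/R)^2 .$$
For any other item the total cost is at most $Ce^{5|S_\xi|}w_\xi$, but then
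$$(1+\diam\xi/R')^4\leq C\ell^{-4}(1+\diam\xi/R)^4 .$$
Since $|\cC_j|=\ell^3|\cC_{j+1}|$, the bound \eqref{items} gives $\norm{\Theta_j}\leq C\ell^3\ell^{-7/2}=C\ell^{-1/2}$. This ends the proof of Proposition \ref{step}. \qed

\subsubsection{List of constants}
The constants are chosen in the order of the following table. None of them depends on $L$ or $M$.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Constant & depends on & chosen in\\
\hline
$C_2$, $\ell_0$ & nothing & Lemma \ref{large}, Sections 4.2 and 4.3\\
$b$, $\kappa_0$, $\rho_0$, $C_1$ & $\ell_0$ & Proposition \ref{step}\\
$\rho$, $\eta_0$ & $\ell_0$ & proof of Theorem \ref{zeros}\\
$\mathsf c$, $R_0$ & $h$, $\gamma$ & Lemma \ref{loops}\\
$\sigma$ & $R_0$, $\ell_0$ & Lemma \ref{frd}\\
$\eta_1$, $T$, $r_0$, $\alpha_0$ & all of the above & Lemma \ref{loops}\\
\hline
\end{tabular}
\end{center}

\section*{Appendix: Derivation of the Gaussian representation}
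We recall the classical argument which leads to \eqref{HS}. Let $H_{\rm int}$ be the second term in \eqref{H}, and let $\Gamma$ be the multiplicative second quantization. Put $\tau_q=q/p$ for $0\leq q\leq p$. The operators $N_x$ commute, and $\kappa^2\sigma^2=\alpha T$. Hence \eqref{cov} gives
$$e^{-TH_{\rm int}/p}=\EE\,\Gamma\big(e^{i\kappa(\phi_k(\tau_q)-\phi_k(\tau_{q-1}))}\big).$$
This is where $\alpha\geq0$ is needed. The increments are independent, so that
$$\big(e^{-TH_{\rm int}/p}e^{-Td\Gamma(h)/p}\big)^p=\EE\,\Gamma\Big(\Omega_k\prod_{q=p-1}^{0}e^{-i\kappa\phi_k(\tau_q)}e^{-Th/p}e^{i\kappa\phi_k(\tau_q)}\Big),$$
where later times stand on the left. The paths are continuous, so the product converges to $Y_k(1)$ as $p\to\infty$. The integrand is bounded by $e^{T\norm{d\Gamma(h)}}$. By Trotter's formula and dominated convergence, $e^{-TH_L}=\EE\,\Gamma(U_k)$. We multiply $M$ independent copies of this identity and use $\tr\Gamma(U)=\det(1+U)$. This gives \eqref{HS}.

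\end{document}
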